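\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{problem}{Singular Kirwan Problem}
\theoremstyle{definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{\mathbf m}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Sym}{\operatorname{Sym}}
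\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\slope}{\operatorname{sl}}

\begin{document}

\title{Integral Kirwan Surjectivity for Singular Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McGerty and Nevins proved that tautological classes generate the integral cohomology of a Nakajima quiver variety with nondegenerate stability. We remove the hypotheses on stability and framing while keeping integer coefficients. For every quiver, dimension vector, stability condition and central value of the moment map, the tautological classes in the Borel--Moore homology of the semistable stack are exactly those whose support, over the equivariant cohomology of a point, lies on the scalars. The same holds in every complex-oriented theory and in equivariant $K$-theory. Earlier extensions to singular quiver varieties required rational coefficients.
\end{abstract}

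\maketitle

\section{Introduction}
Let a reductive group $\G$ act on a symplectic vector space $\M$, and let $Z^{\sst}$ be the semistable part of a central fibre of the moment map. The stack $Z^{\sst}/\G$ is usually singular, but it carries a virtual fundamental class. Cap product with this class defines a \emph{Kirwan map}
\begin{equation}\label{kappa}
\kappa: H^*_\G(\pt)\longrightarrow H_*(Z^{\sst}/\G),\qquad f\mapsto f\cap[Z^{\sst}]^{\vir}.
\end{equation}
When all semistable points are stable, $\kappa$ is Poincar\'e dual to the usual restriction map.

\begin{problem}
Which classes lie in the image of $\kappa$?
\end{problem}

\begin{convention}
$H_*$ always means Borel--Moore homology. Coefficients are in $\Z$ unless others are named.
\end{convention}

We solve this problem for all quivers. The data are:
\begin{enumerate}
\item a finite quiver $Q=(I,\Omega)$, loops allowed, and a nonzero $\alpha\in\Z_{\geq0}^I$;
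\item the group $\G=\prod_i GL_{\alpha_i}$, acting on $\M=T^*\operatorname{Rep}(Q,\alpha)$ with moment map $\mu$;
\item any $\theta\in\Z^I$ and $\lambda\in\C^I$ with $\theta\cdot\alpha=\lambda\cdot\alpha=0$.
\end{enumerate}
Put $Z=\mu^{-1}(\lambda)$, and let $Z^{\sst}\subset\M^{\sst}$ be the $\theta$-semistable loci. The scalars $\C^*\subset\G$ act trivially, so $\mu-\lambda$ takes values in the dual of $\g_0=\operatorname{Lie}(\G)/\C$. The Thom class of $\g_0^*$ pulls back to the (reduced) virtual class
\[
[Z^{\sst}]^{\vir}\in H^*_\G(\M^{\sst},\M^{\sst}\setminus Z^{\sst})=H_*(Z^{\sst}/\G).
\]
Write $\Lambda_\alpha=H^*_\G(\pt)$ for the polynomial ring in the tautological Chern classes, and $J$ for the kernel of the restriction $\Lambda_\alpha\to H^*_{\C^*}(\pt)$ to the scalars. Call a class \emph{centrally supported} if a power of $J$ kills it.

\begin{thm}\label{main}
For all $Q,\alpha,\theta,\lambda$, the image of the integral Kirwan map \eqref{kappa} is exactly the group of centrally supported classes. It is a direct summand of the abelian group $H_*(Z^{\sst}/\G)$. The ring $T_\alpha=\Lambda_\alpha/\ker\kappa$ is independent of $\theta$ and $\lambda$.
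\end{thm}

Suppose every point of $Z^{\sst}$ is stable. Then $Z^{\sst}/\G$ fibres over a smooth variety $\mathfrak M$ with fibre $B\C^*$. Elements of $J$ vanish on the fibres, so they act nilpotently, and Theorem \ref{main} says that $H^*_\G(\pt)\to H^*_\G(Z^{\sst})$ is onto. Nakajima's framed varieties arise when some $\alpha_i$ equals $1$ \cite{CB}. In that case $H^*_\G(Z^{\sst})=H^*(\mathfrak M)[u]$, and we recover the main theorem of McGerty and Nevins \cite{MN}. Our proof does not use theirs.

For singular $Z^{\sst}$ we do not assert that the ordinary cohomology is tautological. We do obtain part (1) of the following.

\begin{corollary}\label{cor}
\mbox{}
\begin{enumerate}
\item The map $H^*_\G(\pt)\to H^*_\G(Z^{\sst})/\operatorname{Ann}[Z^{\sst}]^{\vir}$ is surjective.
\item Let $\lambda=0$. An integral class whose rationalization lies in the affinized BPS cohomology is an integer polynomial in the tautological Chern classes, capped with $[Z^{\sst}]^{\vir}$.
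\end{enumerate}
\end{corollary}

The definition of $\kappa$ needs only a Thom class. In a complex-oriented theory, $\Lambda_\alpha$ acts through the Chern classes of that theory.

\begin{thm}\label{oriented}
Let $Q,\alpha,\theta,\lambda$ be arbitrary.
\begin{enumerate}
\item For every complex-oriented cohomology theory $E$, the image of the Borel-equivariant Kirwan map $E^*(B\G)\to E^*_\G(\M^{\sst},\M^{\sst}\setminus Z^{\sst})$ is the set of centrally supported classes.
\item In uncompleted topological $K$-theory, equivariant for a maximal compact subgroup, the image of $K_\G(\pt)\to K^*_\G(\M^{\sst},\M^{\sst}\setminus Z^{\sst})$ is the set of classes killed by a power of $J_K=\ker\big(K_\G(\pt)\to K_{\C^*}(\pt)\big)$.
\end{enumerate}
\end{thm}

Part (1) includes ordinary cohomology with any coefficient ring. Its hypothesis cannot be weakened among multiplicative theories: surjectivity for the quiver variety $T^*\mathbb P^1$ is precisely the existence of a complex orientation.

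We also determine the classes that $\kappa$ misses. Let $J_r\subset\Lambda_\alpha$ consist of the polynomials that vanish whenever the Chern roots take at most $r$ distinct values, so that $J_1=J$. Let $F_r\subset H_*(Z^{\sst}/\G)$ consist of the classes killed by a power of $J_r$, and put $F_0=0$.

\begin{thm}\label{cokernel}
There are isomorphisms of $\Lambda_\alpha$-modules
\[
F_r/F_{r-1}\cong\Big(\bigoplus T_{\beta_1}\otimes\dots\otimes T_{\beta_r}\Big)^{\mathfrak S_r},
\]
where the sum is over nonzero $\beta_j$ with $\sum\beta_j=\alpha$ and $\theta\cdot\beta_j=\lambda\cdot\beta_j=0$. Thus $\kappa$ is onto if and only if $\alpha$ is not a sum of two or more positive roots orthogonal to $\theta$ and $\lambda$.
\end{thm}

\begin{corollary}\label{torus}
Let a torus $\T$ rescale the arrows of $Q$, and rescale the reversed arrows inversely. The image of the $\T$-equivariant Kirwan map is a free direct summand of $H^\T_*(Z^{\sst}/\G)$ over $H^*_\T(\pt)$, and it reduces to $F_1$ modulo $H^{>0}_\T(\pt)$.
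\end{corollary}

The closest earlier results have rational coefficients. For $\lambda=0$ and every $\theta$, Davison and Hennecart \cite[Theorem 1.1]{DH} prove that the image of $\kappa\otimes\Q$ is the affinized BPS cohomology; they also treat $\lambda\neq0$. Schiffmann and Vasserot \cite[Theorem 3.1]{SV} give an independent proof for $\theta=\lambda=0$. Both follow a theorem for symplectic surfaces \cite{DHKSV}. The rational homology of $Z^{\sst}/\G$ was computed for $\lambda=0$ by Davison \cite{D2}. Rational generation does not imply integral generation, even when the homology has no torsion. What must be shown is that the tautological lattice is saturated at every prime, including the primes that divide $\alpha$.

The proof has four steps.
\begin{enumerate}
\item We replace $Z/\G$ by the stack of representations of $Q$ with an endomorphism (Section \ref{sec:quivers}).
\item Colliding eigenvalues makes the homology of the nilpotent locus a commutative ring. We show that it is a polynomial ring over $\Z$ on tautological generators (Section \ref{sec:fusion}).
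\item We spread its monomials over the space of eigenvalues to get a basis of $H_*(Z/\G)$.
\item Associated primes tell us which basis elements survive on $Z^{\sst}$ (Section \ref{sec:basis}).
\end{enumerate}
Several ingredients are borrowed. Step (1) is dimensional reduction \cite{D1}. The nilpotent locus and the description of the virtual class by scalar endomorphisms are the basis of the rational argument in \cite{SV}. Our product is a form of the Hall product studied there and in \cite{JN}, whose commutativity over $\Q$ is noted in \cite{SV}. Separating eigenvalues is the factorization coproduct of \cite{KV,DHKSV}. The depth and Euler class arguments go back to Duflot \cite{Du} and Atiyah--Bott \cite{AB}. The main new step is (2), a statement in the spirit of Efimov's theorem \cite{Ef}, but in all characteristics. As in the structure theory of commutative Hopf algebras, a minimal relation must be a $p$th power. A calculation on Jordan strata then rules out such relations.

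\begin{convention}
Varieties are complex. The letter $k$ denotes an algebraically closed coefficient field of any characteristic.
\end{convention}

\section{Topology of Families}
\subsection{Homology of Quotient Stacks}
Let $X$ be an invariant, locally closed, semialgebraic subset of a $G$-variety. As in \cite{EG}, put $H_j(X/G)=H_{j+2\dim U}\big((X\times U)/G\big)$. Here $U$ is an open subset of a representation, with free action and with complement of large codimension. For $\pi:X/G\to S$ we define $\pi_!\Z$ with the same shift. Statements about these objects are read, in degrees above any fixed bound, on such an approximation. If $X$ is closed in a smooth $M$, then $H_*(X/G)=H^*_G(M,M\setminus X)$, and Gysin maps are pullbacks in relative cohomology.

\begin{lemma}\label{half}
Let $f:W\to X$ be equivariant and $X'\subset X$ closed and invariant. If every fibre over $X\setminus X'$ is a closed half-space, then $H_*(f^{-1}X'/G)\to H_*(W/G)$ is an isomorphism.
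\end{lemma}
\begin{proof}
A closed half-space has no compactly supported cohomology, so $f_!\Z$ vanishes off $X'$.
\end{proof}

\subsection{Specialization}
Let $\pi:\cX\to S$ be a morphism from a quotient stack to a variety, and assume that the fibres $\cX_s$ have free, even homology. The constructible sheaf $R^d\pi_!\Z$ has stalks $H_d(\cX_s)^\vee$. For $s'$ near $s$, spreading out germs and dualizing gives a \emph{specialization map} $H_d(\cX_{s'})\to H_d(\cX_s)$.

A \emph{family of classes} of degree $d$ consists of a smooth connected variety $S'$, a morphism $\sigma:S'\to S$, and a class $\gamma\in H_{d+2\dim S'}(\cX\times_SS')$. Its Gysin restriction to $t\in S'$ is written $\gamma(t)\in H_d(\cX_{\sigma(t)})$.

\begin{lemma}\label{family}
\mbox{}
\begin{enumerate}
\item For $t'$ near $t$, the class $\gamma(t')$ specializes to $\gamma(t)$.
\item Let $(\sigma_\m,\gamma_\m)$ be families of degrees $d_\m$, with each $\sigma_\m$ finite and only finitely many $d_\m$ above any bound. Suppose that for every $s$ the classes $\gamma_\m(t)$ with $\sigma_\m(t)=s$ form a basis of $H_*(\cX_s)$. Then for locally closed semialgebraic $Y\subset S$,
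\[
H_*(\pi^{-1}Y)\cong\bigoplus_\m H_{*-d_\m}(\sigma_\m^{-1}Y),
\]
compatibly with open restriction and closed pushforward. If $\sigma_\m^{-1}Y$ is a complex submanifold, its fundamental class corresponds to the pushforward of the restriction of $\gamma_\m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Verdier duality and base change, $\gamma$ is a morphism $\sigma^*\pi_!\Z\to\Z[-d]$ whose stalk at $t$ is pairing with $\gamma(t)$. The induced map of sheaves $\sigma^*R^d\pi_!\Z\to\Z$ gives (1). In (2), the adjoint map $\pi_!\Z\to\bigoplus\sigma_{\m*}\Z[-d_\m]$ is an isomorphism on stalks. Apply $R\Gamma_c(Y,-)$ and dualize.
\end{proof}

\section{Quivers and Moment Maps}\label{sec:quivers}
\subsection{Notation}
Let $V$ be an $I$-graded space of dimension $\alpha$, and put $|\alpha|=\sum\alpha_i$. Write $R=\operatorname{Rep}(Q,\alpha)$ and $\g=\operatorname{Lie}(\G)$, with a subscript $\alpha$ when needed. Then $\M=R\oplus R^*$ is the space of representations of the doubled quiver, and
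\[
\langle\mu(x,y),\xi\rangle=\langle y,[\xi,x]\rangle,\qquad \lambda(\xi)=\sum_i\lambda_i\operatorname{tr}\xi_i .
\]
Put $\chi_\alpha=\dim\g-\dim R$.

A \emph{decomposition} $\alpha=\beta_1+\dots+\beta_r$ always has nonzero parts. Choose a corresponding splitting $V=V^1\oplus\dots\oplus V^r$. Let $P\subset\G$ be the stabilizer of the flag $V^{\leq j}$, with Levi subgroup $L=\prod\G_{\beta_j}$ and nilradical $\n$. The representations preserving the flag form subspaces $R_P=R_L\oplus R_\n$ and $\M_P=\M_L\oplus\M_\n$, split into block diagonal and strictly triangular parts. The ring $\Lambda_L=\bigotimes\Lambda_{\beta_j}$ is finite and free over $\Lambda_\alpha$. Integration over $\G/P$ gives a perfect pairing $\Lambda_L\times\Lambda_L\to\Lambda_\alpha$. We write $\eu$ for Euler classes.

\subsection{Chern Roots and Supports}
A closed point of $\operatorname{Spec}(\Lambda_\alpha\otimes k)$ is a collection of Chern roots, that is, an effective $\Z^I$-valued divisor of degree $\alpha$ on $\mathbb A^1_k$. For a decomposition $\tau=(\beta_1,\dots,\beta_r)$, the divisors $\sum\beta_j[z_j]$ form a closed irreducible set $\Delta_\tau$ of dimension $r$. Its general point determines $\tau$ up to order. The maps $\mathbb A^r_\Z\to\operatorname{Spec}\Lambda_\alpha$ are finite, so in every characteristic the zero set of $J_r$ is the union of the $\Delta_\tau$ with at most $r$ parts.

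\begin{lemma}\label{depth}
Let $M_j$ be nonzero finitely generated graded $\Lambda_{\beta_j}\otimes k$-modules of positive depth, and let $M=M_1\otimes_k\dots\otimes_kM_r$.
\begin{enumerate}
\item Every nonzero $\Lambda_\alpha\otimes k$-submodule of $M$ has Krull dimension at least $r$.
\item Suppose each $M_j$ is supported on the curve $\Delta_{(\beta_j)}$. Then the only associated prime of $M$ is $\prod\Delta_{(\beta_j)}$ over $\Lambda_L\otimes k$, and is $\Delta_\tau$ over $\Lambda_\alpha\otimes k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Depth is additive in tensor products over $k$ and is unchanged under finite ring extensions. It bounds below the dimension of every associated prime. In (2) the support lies in an irreducible set of dimension $r$.
\end{proof}

\subsection{Representations with an Endomorphism}
Define
\[
\cE_\alpha=\{(x,\xi)\in R\times\g : [\xi,x]=0\}/\G .
\]
Let $\cE_\alpha^\lambda$ be the closed subset where $\operatorname{Re}\lambda(\xi)\leq0$. Let $\cE_\alpha^{\mathrm{sc}}=(R\times\C)/\G$ be the locus where $\xi$ is a scalar.

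\begin{prop}\label{reduction}
For every $\lambda\in\C^I$ there is a $\Lambda_\alpha$-linear isomorphism $H_*(Z/\G)\cong H_{*+2\chi_\alpha}(\cE^\lambda_\alpha)$. If $\lambda\cdot\alpha=0$, it takes $[Z]^{\vir}$ to $\pm[\cE^{\mathrm{sc}}_\alpha]$.
\end{prop}
\begin{proof}
Let $W\subset\M\times\g$ be defined by $\operatorname{Re}\langle\mu(x,y)-\lambda,\xi\rangle\geq0$. Apply Lemma \ref{half} to the projections forgetting $\xi$ and $y$. The first identifies $H_*(W/\G)$ with the homology of $(Z\times\g)/\G$. The second identifies it with the homology of the vector bundle with fibre $R^*$ over $\cE^\lambda_\alpha$. This gives the isomorphism.

Now let $W_0\subset\g_0^*\times\g_0$ be defined by $\operatorname{Re}\langle\eta,\xi\rangle\geq0$. By the same lemma, the Thom classes of $0\times\g_0$ and of $\g_0^*\times0$ each freely generate the equivariant cohomology with supports in $W_0$. Hence they agree up to sign. Pull them back along $(\mu-\lambda,\xi):\M\times\g\to\g_0^*\times\g_0$. The preimage of $W_0$ is $W$, and the two classes become $[Z]^{\vir}\times[\g]$ and $[\M\times\C]$.
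\end{proof}

We normalize the isomorphism so that the sign is $+$.

\section{Nilpotent Endomorphisms and Their Fusion Algebra}\label{sec:fusion}
\subsection{Jordan Strata}
Let $\cN_\alpha\subset\cE_\alpha$ be the locus where $\xi$ is nilpotent. Put $A_\alpha=H_*(\cN_\alpha)$ and $A=\bigoplus_\alpha A_\alpha$, with $A_0=\Z$. We call $\alpha$ the \emph{weight}. Let $[\alpha]\in A_\alpha$ be the class of the locus $R/\G$ where $\xi=0$.

The \emph{type} of $\xi$ is the decomposition $\nu=(\nu_1\geq\dots\geq\nu_r)$ formed by the dimension vectors of the nonzero $K_j=\ker\xi^j/\ker\xi^{j-1}$. Write $\nu'\preceq\nu$ if each partial sum of $\nu'$ is at least the corresponding partial sum of $\nu$. The types $\nu'\preceq\nu$ define a closed subset of $\cN_\alpha$.

The stratum of type $\nu$ is $\cN_\nu=R^e/C(e)$, where $e$ has type $\nu$, $C(e)$ is its centralizer, and $R^e=\ker[e,-]$. The reductive quotient of $C(e)$ is the product of the general linear groups of the graded spaces $K_j/\xi K_{j+1}$. So, with $\nu_{r+1}=0$,
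\begin{equation}\label{stratum}
H^*(\cN_\nu)=\bigotimes_j\Lambda_{\nu_j-\nu_{j+1}} .
\end{equation}
This polynomial ring is finite over $\Lambda_\alpha$. It is generated by the Chern classes of the $K_j$, since $c(K_j/\xi K_{j+1})=c(K_j)/c(K_{j+1})$.

The strata have free, even homology, so all long exact sequences of the stratification break into short ones, with any coefficients. Thus $A_\alpha$ is free and even, and the homology of a closed union of strata injects into it. For $\alpha\neq0$, the module $A_\alpha\otimes k$ is finitely generated of positive depth.

Write $\mathsf P(M)=\sum_d\operatorname{rk}(M_{2d})q^d\in\Z((q^{-1}))$. By \eqref{stratum}, $\mathsf P(A_\alpha)$ is the expansion of $\sum_\nu q^{\dim R^e}/|C(e)(\mathbb F_q)|$. Hua's formula \cite{Hua} (see also \cite[Section 1]{HLRV}) states that
\begin{equation}\label{hua}
\sum_\alpha\mathsf P(A_\alpha)z^\alpha=\operatorname{Exp}\Big(\sum_{\alpha\neq0}\frac{\mathsf a_\alpha(q)}{q-1}z^\alpha\Big).
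\end{equation}
Here $\operatorname{Exp}\big(\sum c_{\alpha,d}q^dz^\alpha\big)=\prod(1-q^dz^\alpha)^{-c_{\alpha,d}}$, and $\mathsf a_\alpha\in\Z[q]$ is the Kac polynomial. It is nonzero exactly when $\alpha$ is a positive root \cite{Kac}.

\subsection{The Fusion Product}
Taking eigenvalues of $\xi$ defines $\pi:\cE_\alpha\to S_\alpha=\Sym^\alpha\C:=\prod_i\Sym^{\alpha_i}\C$. The representation $x$ preserves generalized eigenspaces. So for disjoint open discs $D_j$,
\begin{equation}\label{factor}
\pi^{-1}\Big(\prod_j\Sym^{\beta_j}D_j\Big)=\prod_j\pi^{-1}\big(\Sym^{\beta_j}D_j\big).
\end{equation}
In particular the fibre over $s=\sum\beta_j[z_j]$, with the $z_j$ distinct, is $\prod\cN_{\beta_j}$.

The sheaves $R^d\pi_!\Z$ are equivariant for dilation of $\xi$. Hence every germ at $\alpha[0]$ extends uniquely to a global section. Evaluating at $s$ and dualizing gives a $\Lambda_\alpha$-linear map of degree zero
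\begin{equation}\label{product}
A_{\beta_1}\otimes\dots\otimes A_{\beta_r}\longrightarrow A_\alpha .
\end{equation}

\begin{prop}\label{fusion}
The maps \eqref{product} make $A$ a commutative ring. Each specialization map of $\pi$ multiplies together the factors belonging to colliding eigenvalues.
\end{prop}
\begin{proof}
The family $\pi$ becomes trivial over the space $\Conf_r$ of $r$ distinct ordered points. Since $\Conf_r$ is connected, \eqref{product} does not depend on the $z_j$. All degrees are even, so it is symmetric. The assertion on specialization follows from \eqref{factor}, the K\"unneth formula and translation invariance. Colliding the points in two stages now gives associativity.
\end{proof}

\subsection{Products of Tautological Classes}
For $h\in\Lambda_L$, write $h[\beta_1|\cdots|\beta_r]$ for the image of $h\cap([\beta_1]\otimes\dots\otimes[\beta_r])$ under \eqref{product}. The commutator $[\xi,x]$ is a section of the bundle with fibre $R_\n$ on $(R_P\times\n)/P$. Its zero locus maps properly to $\cN_\alpha$ and carries a localized Euler class $\varepsilon$.

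\begin{lemma}\label{hall}
The class $h[\beta_1|\cdots|\beta_r]$ is the pushforward of $h\cap\varepsilon$.
\end{lemma}
\begin{proof}
Let $z\in\C^r$ act on $V^j$ by $z_j$, and allow $\xi$ to range over $z+\n$. The commutator still lies in $R_\n$. The same recipe therefore gives a family of classes $\gamma$ over $\C^r\to S_\alpha$, and $\gamma(0)$ is the stated pushforward. If the $z_j$ are distinct, then $z+\n$ is one $P$-orbit with stabilizer $L$, and $[z,-]$ is invertible on $R_\n$. So $\gamma(z)=h\cap[R_L/L]$. Apply Lemma \ref{family}(1).
\end{proof}

For a type $\nu$, call $h[\nu_1|\cdots|\nu_r]$ a \emph{standard product} of type $\nu$. Its \emph{leading term} is $h(K_1,\dots,K_r)\in H^*(\cN_\nu)$.

\begin{prop}\label{standard}
A standard product of type $\nu$ is supported on the strata $\nu'\preceq\nu$, and it restricts on $\cN_\nu$ to its leading term. Every element of $A_\alpha$, or of $A_\alpha\otimes k$, is a sum of standard products of distinct types with nonzero leading terms.
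\end{prop}
\begin{proof}
If $\xi\in\n$, then $V^{\leq j}\subset\ker\xi^j$, which gives the support. If $\xi=e$ has type $\nu$, these inclusions are equalities. So the open part of $\n/P$ of type $\nu$ is $BC(e)$, and $R^e\subset R_P$. Counting homomorphisms of nilpotent $\C[t]$-modules gives
\[
\dim R^e=\sum_{(i\to i')\in\Omega}\ \sum_j\nu_{j,i}\,\nu_{j,i'}=\dim R_L .
\]
Hence $[e,-]:R_P\to R_\n$ is onto, and $\varepsilon$ restricts to $[\cN_\nu]$. This proves the first assertion. The Chern classes of the $K_j$ generate \eqref{stratum}, so every class on $\cN_\nu$ is a leading term. The second assertion follows by descending induction on the strata.
\end{proof}

\begin{corollary}\label{frobenius}
If $k$ has characteristic $p$ and $0\neq a\in A_\alpha\otimes k$, then $a^p\neq0$.
\end{corollary}
\begin{proof}
Let $\nu^{(p)}$ be the type obtained by repeating each $\nu_j$ exactly $p$ times. On $\cN_{\nu^{(p)}}$, the map $\xi$ identifies the bundles $K_{pj},K_{pj-1},\dots,K_{pj-p+1}$. By \eqref{stratum} there is a ring isomorphism $H^*(\cN_\nu)\cong H^*(\cN_{\nu^{(p)}})$ taking $c(K_j)$ to $c(K_{pj})$. Thus the $p$th power of $(f_1[\nu_1])\cdots(f_r[\nu_r])$ is a standard product of type $\nu^{(p)}$, and its leading term is the $p$th power of the original one. Since Frobenius is additive, this holds for every standard product.

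Write $a=\sum a_\nu$ as in Proposition \ref{standard}, and take $\nu$ maximal among the types present. Then $\nu^{(p)}$ is maximal among the types present in $a^p=\sum a_\nu^p$. Its leading term is the $p$th power of a nonzero element of a polynomial ring. So $a^p\neq0$.
\end{proof}

\subsection{Indecomposables}
Let $A_+$ be the part of $A$ of nonzero weight. From now on $T_\alpha$ denotes the weight $\alpha$ part of $A_+/A_+^2$; we will see that it agrees with the ring in Theorem \ref{main}. By Proposition \ref{standard}, the class $[\alpha]$ generates it. Thus $T_\alpha=\Lambda_\alpha/\mathfrak a_\alpha$ for an ideal $\mathfrak a_\alpha$.

\begin{lemma}\label{support}
A power of $J$ kills $T_\alpha$. If $T_\alpha\otimes k$ is nonzero, it has positive depth.
\end{lemma}
\begin{proof}
Let $\alpha=\beta_1+\beta_2$ and $h\in\Lambda_L$. Multiplying $\varepsilon$ by $\eu(\n)$ imposes $\xi=0$, where the commutator vanishes identically. The result is $\eu(R_\n)\cap[R_P/P]$. Lemma \ref{hall} therefore gives
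\[
\big(h\eu(\n)\big)[\beta_1|\beta_2]=\Big(\int_{\G/P}h\,\eu(R/R_L)\Big)[\alpha],
\]
so the integral belongs to $\mathfrak a_\alpha$.

Let $s$ be a $k$-point of $\operatorname{Spec}\Lambda_\alpha$ outside $\Delta_{(\alpha)}$. Write $s=s_1+s_2$ with disjoint nonempty supports, and let $\beta_j=\deg s_j$. The class $\eu(R/R_L)$ is a product of differences between roots of $V^1$ and roots of $V^2$. It is nonzero at $(s_1,s_2)$, hence nonzero in the fibre of $\Lambda_L$ at $s$. As the pairing is perfect, one of the integrals above is nonzero at $s$. This holds for every $k$, so $J$ lies in the radical of $\mathfrak a_\alpha$.

Tensoring with a line defines an action $B\C^*\times\cE_\alpha\to\cE_\alpha$ over $S_\alpha$. Pullback along it commutes with specialization, and the action on $\prod\cN_{\beta_j}$ is diagonal. We obtain a ring homomorphism $A\to A[u]$ that preserves weights. It changes $f[\alpha]$ by adding $u$ to every Chern root in $f$. Hence the image of $\mathfrak a_\alpha$ in $\Lambda_\alpha\otimes k$ generates a translation-invariant ideal. Translations permute the finitely many associated primes of $T_\alpha\otimes k$. The origin has infinite orbit, so it is not one of them.
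\end{proof}

\subsection{Freeness}
\begin{thm}\label{polynomial}
Each $T_\alpha$ is a free abelian group, with $\mathsf P(T_\alpha)=\mathsf a_\alpha(q)/(q-1)$. Choose homogeneous $f_b\in\Lambda_{\beta(b)}$, for $b$ in a set $\mathsf B$, lifting a basis of $\bigoplus_\beta T_\beta$. Then $A$ is the polynomial ring over $\Z$ on the classes $a_b=f_b[\beta(b)]$.
\end{thm}
\begin{proof}
We first work over $k$, dropping it from the notation. Lifting a homogeneous basis of $\bigoplus T_\beta$ gives a surjection $\cP\to A$ from a polynomial ring. Assume it is bijective in weights less than $\alpha$. Its kernel $N$ in weight $\alpha$ lies in $D=(\cP_+^2)_\alpha$. Let $D'$ be the weight $\alpha$ part of the module of differential forms $\cP_+\,d\cP$, and set
\[
U=\bigoplus_{\beta+\beta'=\alpha,\ \beta,\beta'\neq0}A_\beta\otimes A_{\beta'} .
\]
By induction we have surjections $U\to D$ and $U\to D'$, given by $a\otimes b\mapsto ab$ and $a\otimes b\mapsto a\,db$. Inspection of monomials shows that their kernels are spanned, for $a,b,c\in A_+$, by
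\[
a\otimes b-b\otimes a,\quad ab\otimes c-a\otimes bc,\qquad\text{respectively}\qquad a\otimes bc-ab\otimes c-ac\otimes b .
\]
These spans are images of $\Lambda_\alpha$-linear maps. So $D$ and $D'$ are finitely generated $\Lambda_\alpha$-modules, and $N$ is a submodule of $D$. The differential $d:D\to D'$ is $\Lambda_\alpha$-linear, being induced by $a\otimes b\mapsto a\otimes b+b\otimes a$.

Filtering by $|\beta'|$, we see that $D'$ is an iterated extension of the modules $A_\beta\otimes T_{\beta'}$. By Lemmas \ref{depth}(1) and \ref{support}, every nonzero submodule of $D'$ has Krull dimension at least two.

On the other hand, induction and \eqref{hua} give $\mathsf P(T_\beta)=\mathsf a_\beta/(q-1)$ for $\beta<\alpha$. Comparing coefficients of $z^\alpha$ then gives
\[
\mathsf P(N)=\mathsf P(T_\alpha)-\mathsf a_\alpha(q)/(q-1).
\]
By Lemma \ref{support}, $T_\alpha$ has Krull dimension at most one. So the right side has bounded coefficients, and $N$ has Krull dimension at most one. Therefore $dN=0$.

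In characteristic zero this forces $N=0$. In characteristic $p$, each element of $N$ is a $p$th power $a^p$ with $a\in\cP_{\alpha/p}=A_{\alpha/p}$, and $a=0$ by Corollary \ref{frobenius}. This completes the induction.

We conclude that $\mathsf P(T_\alpha\otimes k)=\mathsf a_\alpha/(q-1)$ for every $k$. Since $T_\alpha$ is finitely generated in each degree, it is free. The surjection $\Z[a_b]\to A$ is injective because it is so over $\C$.
\end{proof}

\section{A Basis for the Homology of $Z^{\sst}/\G$}\label{sec:basis}
\subsection{Divided Powers of Tautological Classes}
Let $a^\m=\prod a_b^{m_b}$ be a monomial of weight $\alpha$ and length $|\m|=r$. Put $S_\m=\prod_b\Sym^{m_b}\C\cong\C^r$. Weighting each point labelled $b$ by $\beta(b)$ defines a finite map $\sigma_\m:S_\m\to S_\alpha$.

\begin{construction}
List the factors of $a^\m$ as $a_{b_1},\dots,a_{b_r}$, and let $L=\prod\G_{\beta(b_j)}$ and $\mathfrak S_\m=\prod\mathfrak S_{m_b}$. Let $S_\m^\circ=\Conf_r/\mathfrak S_\m$ be the open set of distinct points. Semisimple $\xi$ form the closed substack
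\[
(\Conf_r\times R_L)/(L\rtimes\mathfrak S_\m)\ \subset\ \cE_\alpha\times_{S_\alpha}S_\m^\circ .
\]
Represent each $f_b$ by an algebraic cycle on a product of Grassmannians approximating $B\G_{\beta(b)}$. The product of the cycles for $b_1,\dots,b_r$ pulls back to an $\mathfrak S_\m$-invariant cycle on the approximation to $(\Conf_r\times R_L)/L$. Since $\mathfrak S_\m$ acts freely there, this cycle descends. We get an equivariant Chow class on $\cE_\alpha\times_{S_\alpha}S^\circ_\m$. Restriction of Chow groups to open subsets is surjective, so it extends to $\cE_\alpha\times_{S_\alpha}S_\m$. Let $\gamma_\m$ be the homology class of an extension, and let $c_\m\in H_*(\cE_\alpha)$ be its pushforward. For $r=1$ this gives $c_b=f_b\cap[\cE^{\mathrm{sc}}_\alpha]$.
\end{construction}

Let $C^\lambda_\alpha$ be the span of those $c_\m$ for which every factor $a_b$ of $a^\m$ satisfies $\lambda\cdot\beta(b)=0$. Let $C^\lambda_{\alpha,r}$ be the span of those that also have $|\m|\leq r$.

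\begin{prop}\label{basis}
\mbox{}
\begin{enumerate}
\item The $c_\m$ form a basis of $H_*(\cE_\alpha)$. For any $\lambda$, pushforward identifies $H_*(\cE_\alpha^\lambda)$ with $C_\alpha^\lambda$.
\item The annihilator of $[\cE^{\mathrm{sc}}_\alpha]\in H_*(\cE_\alpha)$ is $\mathfrak a_\alpha$. So this class generates a copy of $T_\alpha$, with basis the $c_b$.
\item Each $C^\lambda_{\alpha,r}$ is a $\Lambda_\alpha$-submodule, and
\[
C^\lambda_{\alpha,r}/C^\lambda_{\alpha,r-1}\cong\Big(\bigoplus T_{\beta_1}\otimes\dots\otimes T_{\beta_r}\Big)^{\mathfrak S_r},
\]
where the sum is over decompositions of $\alpha$ with all $\lambda\cdot\beta_j=0$. The same holds over $k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A point $t\in S_\m$ is a factorization $a^\m=\prod_za^{\m_z}$ indexed by finitely many $z\in\C$. We claim that $\gamma_\m(t)=\bigotimes_za^{\m_z}$. This holds on $S_\m^\circ$ by construction, and then everywhere by Lemma \ref{family}(1) and Proposition \ref{fusion}. By Theorem \ref{polynomial}, these classes form a basis of the homology of each fibre of $\pi$. Lemma \ref{family}(2) now gives
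\begin{equation}\label{decomp}
H_*(\pi^{-1}Y)\cong\bigoplus_\m H_{*-\deg a^\m}(\sigma_\m^{-1}Y).
\end{equation}
Taking $Y=S_\alpha$ gives the basis. Next take $Y=\{\operatorname{Re}\lambda\leq0\}$. The function $\lambda\circ\sigma_\m$ is $\sum_b(\lambda\cdot\beta(b))\,t_b$, where the coordinate $t_b$ is the sum of the points labelled $b$. So $\sigma_\m^{-1}Y$ is all of $S_\m$ if these coefficients vanish, and is a closed half-space otherwise.

(2) Take for $Y$ the line of divisors $\alpha[z]$, so that $\pi^{-1}Y=\cN_\alpha\times\C$. Each $\sigma_\m^{-1}Y$ is a line, whose fundamental class corresponds to $a^\m\times[\C]$. Its image in $H_2(S_\m)$ is zero if $|\m|\geq2$ and is a generator if $|\m|=1$. Thus the map $A_\alpha\to H_*(\cE_\alpha)$, $a\mapsto a\times[\C]$, has kernel $(A_+^2)_\alpha$. It sends $[\alpha]$ to $[\cE^{\mathrm{sc}}_\alpha]$.

(3) Choose disjoint discs $D_1,\dots,D_r$. Let $Y_r$ be the open set of divisors that are supported in $\bigcup D_j$ and meet every $D_j$. Since $\Sym^mD_j$ is an open cell, \eqref{decomp} shows that $H_*(\cE_\beta)$ restricts isomorphically to $H_*(\pi^{-1}\Sym^\beta D_j)$. By \eqref{factor}, restriction to $\pi^{-1}Y_r$ is therefore a $\Lambda_\alpha$-linear map
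\[
\delta_r:H_*(\cE_\alpha)\longrightarrow\bigoplus H_*(\cE_{\beta_1})\otimes\dots\otimes H_*(\cE_{\beta_r}).
\]
The open set $\sigma_\m^{-1}Y_r$ is nonempty exactly when $|\m|\geq r$. So \eqref{decomp} gives $\ker\delta_r=C^0_{\alpha,r-1}$. With (1), this shows that the $C^\lambda_{\alpha,r}$ are submodules.

If $|\m|=r$, then $\sigma_\m^{-1}Y_r\subset S_\m^\circ$ has one component $\prod D_j$ for each distinct ordering $(b_1,\dots,b_r)$ of the factors of $a^\m$. By construction, $\delta_r(c_\m)$ is the sum of the corresponding tensors $c_{b_1}\otimes\dots\otimes c_{b_r}$. These orbit sums form a basis of the invariants, over $\Z$ and over $k$.
\end{proof}

\subsection{Imposing Stability}
In this subsection $\theta\cdot\alpha$ and $\lambda\cdot\alpha$ are arbitrary. Use the slope $\slope(\beta)=-\theta\cdot\beta/|\beta|$, and call a representation semistable if no subrepresentation has larger slope. For $\theta\cdot\alpha=0$ this is King's condition \cite{King}.

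Let $C_\alpha^{\lambda,\theta}\subset C^\lambda_\alpha$ be spanned by those $c_\m$ whose factors all have slope $\slope(\alpha)$. It equals $C_\alpha^{\lambda'}$ for $\lambda'=\lambda+t\big(\theta+\slope(\alpha)(1,\dots,1)\big)$ with $t\in\C$ general. So it is a submodule, and Proposition \ref{basis}(3) applies to it. We identify $H_*(Z/\G)$ with $C^\lambda_\alpha$, using Proposition \ref{reduction} and its shift of degree.

\begin{prop}\label{stability}
Restriction $C_\alpha^{\lambda,\theta}\to H_*(Z^{\sst}/\G)$ is an isomorphism.
\end{prop}
\begin{proof}
We use induction on $|\alpha|$, and first take coefficients in $k$. The complement of $\M^{\sst}$ is a union of Harder--Narasimhan strata \cite[Section 3]{Re}. They are indexed by decompositions $\alpha=\alpha_1+\dots+\alpha_r$ with $r\geq2$ and strictly decreasing slopes. Each stratum is a smooth subvariety $\mathbb S=\G\times_P(\M_L^{\sst}\times\M_\n)$, where $\M_L^{\sst}=\prod\M_{\alpha_j}^{\sst}$. The strata can be added to $\M^{\sst}$ one at a time, so that each $\mathbb S$ is closed in the open set $\mathbb U$ obtained so far.

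\emph{Step 1: the homology of a stratum.} Put $Z_L=\prod Z^{\sst}_{\alpha_j}$, and identify $\g^*$ with $\g$ by the trace. Then $Z\cap\mathbb S=\G\times_PZ_P$, where $Z_P$ is the zero locus of $\mu-\lambda:Z_L\times\M_\n\to\n$. For $j<l$, the $(j,l)$ block of this map is linear in the $(j,l)$ block of $\M_\n$, up to terms involving blocks nearer the diagonal. The kernel of the transpose of that linear map is the space of homomorphisms $V^j\to V^l$ of representations of the doubled quiver. This space is zero, because both are semistable and $V^j$ has larger slope.

So the zero locus is transverse in each fibre, and $Z_P\to Z_L$ is a tower of affine bundles. The relative dimension of $Z_P/P\to Z_L/L$ is $\dim\M_\n-2\dim\n=\sum\chi_{\alpha_j}-\chi_\alpha$. By induction we get an isomorphism preserving the shifted degrees,
\begin{equation}\label{HN}
H_*\big((Z\cap\mathbb S)/\G\big)\cong H_*(Z_L/L)\cong\bigotimes_jC^{\lambda,\theta}_{\alpha_j}.
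\end{equation}
By Proposition \ref{basis}(3), this module has a filtration whose quotients embed in sums of modules $\bigotimes_{j,l}T_{\beta_{j,l}}$. Here $\sum_l\beta_{j,l}=\alpha_j$ and $\slope(\beta_{j,l})=\slope(\alpha_j)$. Lemmas \ref{depth}(2) and \ref{support} have two consequences for \eqref{HN}:
\begin{enumerate}
\item[(a)] The class $\eu(\M/\M_P)$ acts injectively, since it is a product of differences of roots from different blocks.
\item[(b)] Every associated prime over $\Lambda_\alpha\otimes k$ is a $\Delta_\tau$ in which $\tau$ has parts of different slopes.
\end{enumerate}

\emph{Step 2: the stratum injects.} Push a class of \eqref{HN} into $H_*((Z\cap\mathbb U)/\G)$, pass to $L$-equivariant homology, and take the Gysin restriction to $\M_L^{\sst}$. Restriction to $\mathbb S$ multiplies the class by the Euler class of the normal bundle $N$ of $\mathbb S$. Further restriction to $\M_L^{\sst}$ multiplies it by $\eu(\n)$, because $Z_P$ is a transverse zero locus in $Z_L\times\M_\n$. On $\M_L^{\sst}$ there is an exact sequence
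\[
0\to\g/\operatorname{Lie}(P)\to\M/\M_P\to N\to0,
\]
and $\g/\operatorname{Lie}(P)\cong\n^*$. So the composite is multiplication by $\pm\eu(\M/\M_P)$. By (a), the pushforward is injective.

\emph{Step 3: a complement.} By Step 2, the long exact sequences of the stratification break into short ones. So $C^\lambda_\alpha\to H_*(Z^{\sst}/\G)$ is onto, and its kernel $C'$ is an iterated extension of the modules \eqref{HN}. The associated primes of $C_\alpha^{\lambda,\theta}$ are sets $\Delta_\tau$ in which all parts of $\tau$ have the same slope. By (b), $C'\cap C^{\lambda,\theta}_\alpha$ has no associated prime, so it is zero. Grouping the factors of each monomial by slope shows that $\mathsf P(C^\lambda_\alpha)=\mathsf P(C')+\mathsf P(C^{\lambda,\theta}_\alpha)$. This proves the proposition over $k$.

In particular $H_*(Z^{\sst}/\G;k)$ is even for every $k$. The integral homology is finitely generated in each degree, so it is free and even. Our map is an isomorphism modulo every prime, hence an isomorphism.
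\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{oriented}, and \ref{cokernel}}
We again assume $\theta\cdot\alpha=\lambda\cdot\alpha=0$. Write $C=H_*(Z^{\sst}/\G)=C^{\lambda,\theta}_\alpha$, and let $C_r$ be the span of its basis elements $c_\m$ with $|\m|\leq r$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{cokernel}]
By Propositions \ref{reduction}, \ref{basis}(2) and \ref{stability}, the map $\kappa$ has kernel $\mathfrak a_\alpha$ and image $C_1$. In view of Proposition \ref{basis}(3), it remains to show that $C_r=F_r$.

By Lemma \ref{support}, a power of $J_r$ kills every product of at most $r$ modules $T_{\beta_j}$ of total weight $\alpha$. Hence $C_r\subset F_r$. Conversely, choose homogeneous generators $g_1,\dots,g_n$ of $J_r$ and consider
\begin{equation}\label{split}
(g_1,\dots,g_n):C/C_r\longrightarrow(C/C_r)^{\oplus n}.
\end{equation}
Over $k$ its kernel has Krull dimension at most $r$. By Lemma \ref{depth}(1), every nonzero submodule of $(C/C_r)\otimes k$ has dimension greater than $r$. So \eqref{split} is injective over every $k$. In each degree it is a map of finitely generated free groups, so it is split injective over $\Z$. Thus $F_r=C_r$.

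The criterion for surjectivity follows because $T_\beta\neq0$ exactly when $\mathsf a_\beta\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $c\in H^*_\G(Z^{\sst})$, the class $c\cap[Z^{\sst}]^{\vir}$ is centrally supported because $[Z^{\sst}]^{\vir}$ is. This gives (1). By \cite[Theorem 1.1]{DH}, the affinized BPS cohomology is $C_1\otimes\Q$. Since $C/C_1$ is free, (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
The homology groups that occur are free and even. So their $\T$-equivariant versions are free over $H^*_\T(\pt)$, on any homogeneous lift of a basis. Lift each $c_b$ to $f_b\cap[\cE^{\mathrm{sc}}_\alpha]$. It suffices to show that every $f\cap[\cE^{\mathrm{sc}}_\alpha]\in H^\T_*(\cE_\alpha)$ lies in the span of these lifts. Indeed, such a relation then holds in the submodule $H_*^\T(\cE^\lambda_\alpha)$, and it passes to $Z^{\sst}$ because Proposition \ref{reduction} is $\T$-equivariant.

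The equivariant map $\delta_2$ kills all multiples of $[\cE^{\mathrm{sc}}_\alpha]$, since $\cE_\alpha^{\mathrm{sc}}$ misses $\pi^{-1}Y_2$. It is injective on the span of the other basis elements, because this is true modulo $H^{>0}_\T(\pt)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oriented}(1)]
Write $C_E=E^*_\G(\M^{\sst},\M^{\sst}\setminus Z^{\sst})$. Since $C$ is free and even, the Atiyah--Hirzebruch spectral sequence for $C_{MU}$ degenerates. Lift each $c_\m$ to $\tilde c_\m\in C_{MU}$, taking $\tilde c_b=\kappa(f_b)$. The orientation $MU\to E$ carries these lifts to $C_E$, so the spectral sequence for $E$ degenerates too. Hence each element of $C_E$ is uniquely a series $\sum e_\m\tilde c_\m$ with $e_\m\in E^*(\pt)$. Let $N_E$ consist of the series involving only the $\tilde c_b$. Clearly $N_E\subset\operatorname{im}\kappa$.

First take $E=MU\otimes\Q$. This is also ordinary cohomology with coefficients in $E^*(\pt)$, and the two Thom classes differ by a unit. By Theorem \ref{main}, $\operatorname{im}\kappa$ is the completed tensor product of $C_1$ with $E^*(\pt)$. It has the same associated graded group as $N_E$, so the two coincide. The Chern roots for $MU$ are a fixed power series in the ordinary ones. So an element of $J$, evaluated on the $MU$ Chern classes, becomes a series with terms in $J\otimes E^*(\pt)$. Hence a power of $J$ kills the virtual class.

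As $MU^*(\pt)$ has no torsion, both conclusions hold for $MU$. They pass to every $E$ by naturality and continuity. Thus $\operatorname{im}\kappa=N_E$, and it is centrally supported. Finally, the associated graded group of $C_E/N_E$ is $(C/C_1)\otimes E^*(\pt)$. The map \eqref{split} is split injective, so it remains injective on this group. Therefore $J$ kills no nonzero element of $C_E/N_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oriented}(2)]
Replace all groups by maximal compact subgroups. Both $\M^{\sst}$ and $\M^{\sst}\setminus Z^{\sst}$ carry invariant real algebraic exhaustion functions, which have finitely many critical values. So the pair has the homotopy type of a finite equivariant CW pair. Its $K$-theory $\mathsf K$ is then finitely generated over $K_\G(\pt)$ \cite{Se}. By \cite{AS}, the completion of $\mathsf K$ at the augmentation ideal is the Borel-equivariant $K$-theory.

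We first show that a power of $J_K$ kills the virtual class. Restriction to a maximal torus is injective, so we may work there. Let $\mathfrak q$ be a prime of the representation ring of the torus that does not contain $J_K$. Let $S$ be its support, the smallest closed subgroup from which it is pulled back. Then $S$ does not consist of scalars. By the localization theorem \cite[Section 4]{Se}, restriction to $S$-fixed points is an isomorphism at $\mathfrak q$.

The eigenspaces of $S$ split $V$ into $r\geq2$ blocks, and $\M^S=\M_L$. On $\M_L$ the moment map annihilates the block scalars $\C^r$. So the component of $\mu-\lambda$ in the nonzero trivial summand $(\C^r/\C)^*$ of $\g_0^*$ is constant. If the constant is nonzero, $Z^S$ is empty. If it is zero, the restricted virtual class is a multiple of the Euler class of a nonzero trivial representation. In both cases the class vanishes at $\mathfrak q$, as required.

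Let $\Gamma\subset\mathsf K$ be the submodule of classes killed by a power of $J_K$, and put $M=\Gamma/\operatorname{im}\kappa$. The $K$-theoretic Chern classes lie in $K_\G(\pt)$, and they map $J$ into $J_K$. By part (1) and exactness of completion, the completion of $M$ is zero. So $\operatorname{Ann}M$ contains a virtual representation of dimension one.

The scalars act trivially on $\M$, so $M$ and $\operatorname{Ann}M$ are graded by their characters. An element $f$ of weight $w$ restricts to $\dim(f)z^w$ in $K_{\C^*}(\pt)=\Z[z^{\pm1}]$. Hence $\operatorname{Ann}M$ generates the unit ideal of $\Z[z^{\pm1}]$. That ring is a finite extension of $K_\G(\pt)/J_K$, so $\operatorname{Ann}M+J_K$ is the unit ideal. Since a power of $J_K$ kills $M$, we conclude that $M=0$.
\end{proof}

\end{document}
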